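# Isoperimetric sets of every size in two-dimensional percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the isoperimetric profile of the giant component of supercritical bond percolation on $\mathbb Z^2$ to leading order, uniformly over all volumes, under wired, free and periodic boundary conditions. As the volume grows, the minimizers are dangling ends, then Wulff droplets and, in the free and periodic cases, finally straight bands. In a box of size $n$ the first transition occurs at a volume of order $\log^4 n$. In particular, the Cheeger sets of the giant component converge to half-squares for every supercritical $p<1$, contrary to a conjecture of Gold. We also show that holes in isoperimetric sets have at most logarithmic diameter. This answers two questions of Biskup, Louidor, Procaccia and Rosenthal.

## 1. Introduction and results

### 1.1 Motivation

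Let $\omega$ be bond percolation on $\mathbb Z^2$ with parameter $p\in(1/2,1)$. Write $\mathbf C^\infty$ for the infinite cluster, $\theta$ for its density, and $\mathrm B(n):=[-n,n]^2\cap\mathbb Z^2$. There are three natural ways to measure the edge boundary $\partial U$ of a subset $U$ of the giant component $\mathbf C^n$.

- *Wired:* $\mathbf C^n$ is the largest cluster of $\mathrm B(n)$, and $\partial U$ is taken in $\mathbf C^\infty$.
- *Free:* $\mathbf C^n$ is the same, and $\partial U$ is taken in $\mathbf C^n$.
- *Periodic:* $\mathrm B(n)$ is made into a torus by wrapping around the edges that leave it in the positive directions. Then $\mathbf C^n$ is its largest cluster, and $\partial U$ is taken in $\mathbf C^n$.

In each case the *isoperimetric profile* is
$$\Phi_n(r):=\min\Big\{\frac{|\partial U|}{|U|}: U\subset \mathbf C^n,\ 0<|U|\le r\Big\},\qquad r=1,\dots,\lfloor|\mathbf C^n|/2\rfloor .$$
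Its last value is the Cheeger constant $\Phi_n$. Bounds of the right order for large $r$ are due to Benjamini and Mossel [4], Mathieu and Remy [15] and Pete [17].

Biskup, Louidor, Procaccia and Rosenthal [5] proved that $n\Phi_n$ converges in the wired case, and that the rescaled minimizers approach a Wulff shape. They did the same for the *anchored* problem, in which $U$ ranges over connected subsets of $\mathbf C^\infty$ that contain the origin and have at most $n$ vertices. Gold [10] and Dembin [7] extended these theorems to higher dimensions.

In the free planar case, Gold [11] proved convergence to a continuum variational problem. He left that problem unsolved, and conjectured that its minimizers are quarters of the Wulff shape or their complements. The free and periodic minimizers, and the size of the holes in isoperimetric sets, are Problems (1) and (5) of [5, Section 1.3].

We solve both problems, and we extend the limit theorems from the single volume $|\mathbf C^n|/2$ to all volumes.

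### 1.2 Results

Give a dual edge weight 1 if it crosses an open edge and weight 0 otherwise. Let $\beta$ be the time constant of this first-passage percolation. It coincides with the boundary norm of [5] (Lemma 5.3). Put
$$W:=\{x: x\cdot y\le\beta(y)\ \ \forall y\},\quad \widehat W:=W/\sqrt{|W|},\quad \varphi:=2\sqrt{|W|},$$
$$\beta_1:=\beta((1,0)),\qquad v_*:=\beta_1^2/|W|.$$
We will see that $1/4<v_*<1/2$. Alexander, Chayes and Chayes [1] proved that the cluster $\mathbf C(0)$ of the origin obeys
$$\mathbb P\big(N\le|\mathbf C(0)|<\infty\big)=\exp\{-(w_p+o(1))\sqrt N\}\tag{1.1}$$
for some $w_p\in(0,\infty)$. Set $a:=4/w_p^2$.

Let $\kappa:=1/2$ in the free case and $\kappa:=1$ otherwise. Define
$$r_n:=\theta^{-1}(\kappa\varphi a)^2\log^4 n,\qquad r_n':=4v_*\theta n^2,$$
except that $r_n':=\infty$ in the wired case. Finally, set
$$\phi_n(r):=\begin{cases}1/r,& r\le a\log^2n,\\ 1/(a\log^2 n),& a\log^2n\le r\le r_n,\\ \kappa\varphi/\sqrt{\theta r},& r_n\le r\le r_n',\\ 4\kappa\beta_1n/r,& r\ge r_n'.\end{cases}$$

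**Theorem 1.1 (Profile).** *Fix $p\in(1/2,1)$, a boundary condition and $\delta>0$. With probability tending to one,*
$$|\Phi_n(r)/\phi_n(r)-1|\le\delta\qquad\text{for all } 1\le r\le|\mathbf C^n|/2 .$$
*For $r\ge10r_n$ this holds almost surely for all large $n$.*

A *droplet* of area $v$ is a translate of $\sqrt v\,\widehat W$ in the wired and periodic cases. In the free case it is the part of the box covered by a copy of $2\sqrt v\,\widehat W$ centered at a corner. A *band* is a rectangle cut off the box by one axis-parallel line (free case), or the region between two axis-parallel circles (periodic case).

**Theorem 1.2 (Shapes).** *In the same setting, the following hold for all $r$ with probability tending to one.*

1. *If $a\log^2n\le r\le(1-\delta)r_n$, every connected minimizer $U$ has $|\partial U|=1$ and $\big||U|/(a\log^2n)-1\big|\le\delta$.*
2. *If $r\ge(1+\delta)r_n$, every minimizer $U$ is connected, has $|U|\ge(1-\delta)r$, and lies within Hausdorff distance $\delta\sqrt r$ of a droplet or band of area $r/\theta$. This shape is a droplet if $r\le(1-\delta)r_n'$ and a band if $r\ge(1+\delta)r_n'$.*

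*For $r\ge10r_n$, part 2 holds almost surely for all large $n$.*

Since $v_*<1/2$, the Cheeger problem lies in the band regime.

**Corollary 1.3 (Cheeger sets).** *Almost surely, in the free case, $n\Phi_n\to\beta_1/\theta$ and the minimizers scaled by $1/n$ approach the four half-squares of $[-1,1]^2$. In the periodic case, $n\Phi_n\to2\beta_1/\theta$ and the minimizers approach the straight bands that cover half of the torus.*

Thus the conjecture of [11] fails for every $p\in(1/2,1)$.

A *hole* of $U$ is a finite component of $\mathbf C^\infty\setminus U$. In the wired problem we count only components contained in $\mathrm B(n)$, since the others cannot be added to $U$.

**Theorem 1.4 (Holes).** *Consider the wired Cheeger problem, or the anchored problem on the event $0\in\mathbf C^\infty$. Almost surely, uniformly over the holes $H$ of all minimizers,*
$$\operatorname{diam}H\le C\log n\quad\text{and}\quad|\partial H|=o(\log n),\qquad n\to\infty .$$
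*In the anchored problem, only $O(\sqrt N\log^2N)$ of the integers $n\le N$ admit a minimizer with a hole.*

### 1.3 Discussion and open problems

(1) *Why the norm matters:* If $\beta$ were linear near an axis, any bisecting graph of small slope would be as good as a straight cut. To obtain bands we therefore prove that $\beta$ is strictly convex (Theorem 2.1). Bonacini and Fiorini [6] have solved the continuum problem on the torus for general surface tensions, including the transition from droplets to bands. The case we need has a short proof, which we include.

(2) *Related work on the norm:* Descriptions of the boundary norm by minimal cuts or first-passage percolation appear in [7, 10, 19]. A recent OpenAI preprint [16] gives a proof of strict convexity for exponential edge weights, which does not cover our weights. Defects relative to a potential, two families of nearly optimal paths, and long geodesics aimed at the ends of a flat face occur both there and here. Our argument proceeds by a telescoping sum over scales and a branching construction, and uses no result of [16].

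(3) *What is left open:* We do not decide whether holes are absent for *all* large $n$, and we give no rates of convergence. Below volume $10r_n$ we claim only convergence in probability.

### 1.4 Outline

Section 2 collects inputs, and Section 3 proves strict convexity. Section 4 passes between lattice sets and polygons, and solves the continuum problem. Section 5 proves the main theorems.

### 1.5 General notation

We write $\|\cdot\|$ for the sup norm, $Q(x,\ell):=x+[-\ell,\ell]^2$, and $|\cdot|$ for cardinality or area. The displacement of a path $\gamma$ is $\Delta\gamma$. Constants $c,C>0$ depend only on $p$ and on their subscripts, and may change from line to line.

## 2. The boundary norm

Let $T(\gamma)$ be the weight of a dual path, and $T(x,y)$ the least weight of a path from $x$ to $y$. Then $T(0,x)=\beta(x)+o(\|x\|)$ almost surely and in mean, and $\mathbb ET(x,y)\ge\beta(y-x)$. Since $p>1/2$, $\beta$ is a norm with the symmetries of the lattice [3, 13].

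**Theorem 2.1.** *The unit sphere of $\beta$ contains no segment. Equivalently, $W$ has no corners.*

### 2.1 Percolation inputs

Besides the Harris and BK inequalities [12], we use three results.

- Kesten [13, Proposition 5.8]: for some $\alpha>0$,
$$\mathbb P\big(\exists\text{ self-avoiding dual }\gamma\text{ from }x\text{ with }k\text{ steps and }T(\gamma)\le\alpha k\big)\le Ce^{-ck}.\tag{2.1}$$
- Talagrand [18] (see also [3, Chapter 3]): for $u\ge0$,
$$\mathbb P\big(|T(x,y)-\mathbb ET(x,y)|\ge u\big)\le C\exp\{-cu^2/\|x-y\|\}.\tag{2.2}$$
- Martin [14]: let $Z_y\ge0$, $y\in\mathbb Z^2$, be i.i.d. Let $S_k$ be their largest sum over a connected set of $k$ sites containing $0$. Then almost surely
$$\limsup_k S_k/k\le C\int_0^\infty\mathbb P(Z_0>s)^{1/2}\,ds.\tag{2.3}$$

### 2.2 Regular points

Let $\mathbf K_m$ be the set of vertices connected to distance $m$ by an open path. Call $x\in\mathbb Z^2$ *$(m,\epsilon)$-regular* if the following hold.

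- (R1) Every dual path $\gamma\subset Q(x,2m)$ has $T(\gamma)\ge\beta(\Delta\gamma)-\epsilon m$.
- (R2) Any two dual vertices of $Q(x,2m)$ are joined by a dual path $\gamma\subset Q(x,Cm)$ with $T(\gamma)\le\beta(\Delta\gamma)+\epsilon m$.
- (R3) In every rectangle in $Q(x,2m)$ with sides at least $m$, the density of $\mathbf K_m$ is within $\epsilon$ of $\theta$.
- (R4) All vertices of $\mathbf K_m\cap Q(x,2m)$ are connected by open paths inside $Q(x,Cm)$.

This event depends only on $Q(x,Cm)$, and
$$\mathbb P(x\text{ is not regular})\le C_\epsilon e^{-c_\epsilon m}.\tag{2.4}$$
For (R1) and (R2) this follows from (2.1) and (2.2). By (2.1), $\mathbf K_m=\mathbf C^\infty$ on $Q(x,2m)$ outside an exponentially unlikely event. Then (R3) follows from Durrett and Schonmann [8], and (R4) from Antal and Pisztora [2].

Put $m_n:=\lceil\log^{5/4}n\rceil$, and let $\epsilon_n\to0$ slowly enough. Almost surely, for large $n$, all points of $\mathrm B(3n)$ and of the torus are $(m_n,\epsilon_n)$-regular.

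The outer contour of a finite open-connected set $A$ is a dual circuit whose weight is at most the number $|\partial A|$ of open edges leaving $A$. So (2.1) gives, almost surely for large $n$,
$$\operatorname{diam}A\le C(|\partial A|+\log n)\qquad\text{if }A\text{ meets }\mathrm B(3n).\tag{2.5}$$

Consequently $\mathbf C^\infty=\mathbf K_{m_n}$ on $\mathrm B(3n)$. By (R3) and (R4), $\mathbf C^n=\mathbf K_{m_n}$ on the torus. In the box, $\mathbf C^n\subset\mathbf K_{m_n}$, with equality at distance at least $Cm_n$ from the walls.

## 3. Strict convexity

The notation introduced in this section is local to it, and all vertices and paths are dual. Suppose that Theorem 2.1 fails, and let $[v_1,v_2]$ be a maximal segment in the unit sphere.

We use coordinates in the basis $v_1,v_2$, with the origin at a vertex. The norm $\|\cdot\|$ and the squares $Q$ refer to these coordinates. Choose $a_0$ so that edges have length at most $a_0$ and every point is within $a_0$ of a vertex. The functional $\rho(x):=x_1+x_2$ satisfies
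$$\rho\le\beta,\quad\text{with equality exactly on }[0,\infty)^2.\tag{3.1}$$

Long geodesics in the directions $v_1$ and $v_2$ turn out to be straight, so they pass through typical regions. Typical squares therefore contain fine nets of nearly optimal paths. These nets offer so many routes that one route can collect a rare gain, and this forces gains to grow too fast.

### 3.1 Gains

The *excess* of a path is $X(\gamma):=T(\gamma)-\rho(\Delta\gamma)$. It is additive, and each step contributes at least $-1$. The *gain* of a bounded region is $G(S):=\max_{\gamma\subset S}(-X(\gamma))\ge0$. Let $\sigma(\ell)$ be the smallest median of $G(Q(0,\ell))$. Define $G^\beta\ge G$ like $G$, with $\beta$ in place of $\rho$.

**Lemma 3.1.** *For $u\ge0$ and $k\in\mathbb N$,*
$$\mathbb P\big(G(S)>k(u+1)\big)\le\mathbb P\big(G(S)>u\big)^k.\tag{3.2}$$
*Moreover, $\sigma(\ell)\to\infty$. For large $\ell$ and all $x$,*
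$$\sigma(\ell)\le\ell^{2/3},\qquad\|G^\beta(Q(x,\ell))\|_{L^4}\le C\ell^{2/3},\qquad \mathbb P\big(G(Q(x,\ell))>2k\sigma(2\ell)\big)\le2^{-k}.$$

*Proof.* Take a self-avoiding path with $-X>k(u+1)$. Cut it whenever $-X$ of the current piece first exceeds $u$. This gives $k$ edge-disjoint pieces with $-X>u$, so BK yields (3.2).

As $p<1$, large squares contain long paths of weight zero along which $\rho$ increases. Hence $\sigma\to\infty$. The next two bounds follow from (2.2), a union bound over endpoints, and $G^\beta\le C\ell$. The last follows from (3.2), because $Q(x,\ell)$ lies in a lattice translate of $Q(0,2\ell)$. ∎

Let $\Gamma=(\Gamma_i)$ be a self-avoiding geodesic from $0$ to a vertex nearest to $(N,0)$. Almost surely, as $N\to\infty$, $X(\Gamma)=o(N)$. By (2.1), $\Gamma$ eventually has at most $C_0N$ steps.

**Lemma 3.2.** *Let $\ell$ be large. For $y\in\ell\mathbb Z^2$, let $Z_y\ge0$ depend only on the edges in $Q(y,10\ell)$. Write $y(z)$ for a point of $\ell\mathbb Z^2$ nearest to $z$. Then almost surely*
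$$\limsup_{N\to\infty}N^{-1}\sum_{z\in\Gamma}Z_{y(z)}\le C\sup_y\|Z_y\|_{L^4}.$$

*Proof.* The part of $\Gamma$ between its first and last visits to $Q(y,\ell)$ has weight at most $C\ell$. Fix a large $C'$. Set $V_y:=C'\ell$ if some self-avoiding path of $\lfloor C'\ell\rfloor$ steps from $Q(y,\ell)$ has weight at most $C\ell$, and $V_y:=C'$ otherwise. Then $\Gamma$ has at most $V_y\ell$ vertices in $Q(y,\ell)$. By (2.1), $\|V_y\|_{L^{12}}\le C$, so
$$\lambda:=\sup_y\|V_yZ_y\|_{L^3}\le C\sup_y\|Z_y\|_{L^4}.$$

Split $\ell\mathbb Z^2$ into boundedly many residue classes, on each of which the $V_yZ_y$ are independent. These variables are dominated by the law with tail $\min\{1,(\lambda/s)^3\}$. In each class, the points $y(z)$ lie in a connected set of at most $CN/\ell$ sites that includes the site next to the origin. Now apply (2.3). ∎

### 3.2 Nets

A *crossing* of a horizontal rectangle of width $b$ is a path inside it that starts within $a_0$ of the left side, ends within $a_0$ of the right side, and never retreats by more than $b$ in the first coordinate. Vertical rectangles are crossed upward in the same way.

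**Lemma 3.3.** *Fix $\eta,\varepsilon\in(0,1)$ and $A\ge1$, and let $m$ be large. Let $S$ be a horizontal $2m\times\varepsilon m$ rectangle. Let $\mathcal E$ be an event of probability at least $\eta$ that depends on the edges within $2Am$ of the center of $S$. Almost surely, for large $N$, $\Gamma$ contains at least $\eta N/(18m)$ edge-disjoint crossings of lattice translates of $S$ for which the corresponding translate of $\mathcal E$ occurs.*

*Proof.* Put $u:=\varepsilon m/10$ and $\ell:=3Km$, where the integer $K\ge A$ is chosen below, independently of $m$. Cut $\Gamma$ into *stretches* at the first passages of its first coordinate over the multiples of $\ell$.

*STEP 1 (Most stretches are straight).* Let $\mathrm{err}(x):=|x_2|+x_1^-$, which is subadditive. By (3.1) and compactness, for every $\zeta>0$,
$$\mathrm{err}(x)\le x_2+\zeta\|x\|+C_\zeta(\beta-\rho)(x).$$
Cut $\Gamma$ also into pieces of $\lfloor u/(8a_0)\rfloor$ steps, with displacements $\Delta_i$. Lemma 3.2 at scale $u$, with $Z_y=G^\beta(Q(y,u))$, gives
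$$\sum_i(\beta-\rho)(\Delta_i)\le X(\Gamma)+Cu^{-1/3}N .$$
The second coordinates of the $\Delta_i$ sum to $O(1)$. Hence $\limsup_NN^{-1}\sum_i\mathrm{err}(\Delta_i)$ tends to zero as $m\to\infty$.

Call a stretch *straight* if $\mathrm{err}(x'-x)\le u$ whenever $x$ precedes $x'$ in it. Any other stretch contains whole pieces of total error at least $u/2$. Since $\ell/u$ does not depend on $m$, at most $N/(4\ell)$ stretches fail to be straight once $m$ is large.

*STEP 2 (Most stretches are typical).* For $y\in u\mathbb Z^2$ and $1\le i\le K$, fix a lattice translate $S_{y,i}$ of $S$ centered within $a_0$ of $y+((3i-\frac32)m,0)$. Call $y$ *poor* if fewer than $\eta K/2$ of the corresponding translates of $\mathcal E$ occur.

These events have range of dependence $O(A)$ in $i$. So a square $Q(y',2\ell)$ contains a poor point with probability at most $C_A(K/\varepsilon)^2e^{-c_{\eta,A}K}$. Apply Lemma 3.2 to the indicators of these events, recalling that a stretch has at least $c\ell$ vertices. For large $K$, at most $N/(4\ell)$ straight stretches start at a vertex whose nearest point $y\in u\mathbb Z^2$ is poor.

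At least $N/(3\ell)$ stretches remain. Each contains crossings of all its $K$ disjoint rectangles $S_{y,i}$, and at least $\eta K/2$ of these qualify. ∎

A *potential* on $S$ is a function $g$ such that every path $\gamma\subset S$ from $x$ to $y$ has nonnegative *defect* $X(\gamma)-g(y)+g(x)$. Defects are additive. One potential is
$$g_S(y):=\min\{X(\gamma):\gamma\subset S\text{ ends at }y\}\in[-G(S),0].$$

Given $\eta,\varepsilon,A$, let $d(m)$ be the least $d\ge0$ with the following property. For every $x$, each horizontal or vertical $2m\times\varepsilon m$ rectangle in $Q(x,m)$ has, with probability at least $1-\eta$, a crossing of $g_{Q(x,Am)}$-defect at most $d$.

**Lemma 3.4.** *For each $\eta$ there are $A$ and $C_\eta$, not depending on $\varepsilon$, such that for $m\ge m_0(\eta,\varepsilon)$ and all $J$,*
$$\sum_{j=0}^Jd(10^jm)\le C_\eta\,\sigma(C_\eta10^Jm).$$

*Proof.* We treat horizontal rectangles; vertical ones are handled by a geodesic toward $(0,N)$. Put $k:=\lceil36C_0m/\eta\rceil$, and choose $A=A(\eta)$ with $Am\ge2m+2a_0k$.

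Let $H_\ell(z):=-g_{Q(z,\ell)}(z)$. It is nonnegative and nondecreasing in $\ell$. Define
$$R_i:=X(\Gamma[i,i+2k])+H_{2Am}(\Gamma_{i+2k})-H_m(\Gamma_i).$$
If the window $\Gamma[i,i+2k]$ meets $Q(x,m)$, then
$$Q(\Gamma_i,m)\subset Q(x,Am)\subset Q(\Gamma_{i+2k},2Am),$$
and $Q(x,Am)$ contains the window. So $R_i$ is at least the $g_{Q(x,Am)}$-defect of the window. In particular, $R_i\ge0$ for every $i$.

Let $0\le d<d(m)$. For some $x$ and $S$, the event that $S$ has no crossing of defect at most $d$ has probability at least $\eta$. Apply Lemma 3.3 to this event. Each of the resulting crossings has at least $m/a_0$ steps. At least $\eta N/(36m)$ of them have at most $k$ steps, because $\Gamma$ has at most $C_0N$ steps.

A window starting less than $m/a_0$ steps before such a short crossing contains it. Thus $R_i>d$ for at least $c\eta N$ indices. Since $\sum_iX(\Gamma[i,i+2k])=o(N)$, we get
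$$c\eta\,d(m)\le\liminf_{N\to\infty}N^{-1}\sum_{z\in\Gamma}\big(H_{2Am}(z)-H_m(z)\big).$$

Now sum over the scales $10^jm$. The summands telescope to at most $\lceil\log_{10}2A\rceil H_\ell(z)$, where $\ell=2A10^Jm$. As $H_\ell(z)\le G(Q(y(z),2\ell))$, Lemmas 3.1 and 3.2 finish the proof. ∎

Divide $Q(z,\ell)$ into 2000 horizontal strips, and also into 2000 vertical strips, of width $b:=\ell/1000$. A *net* is a choice of one crossing of each strip. The square is *$e$-good* if it has a potential and a net whose paths all have defect at most $e$. This depends only on the edges in the square.

**Proposition 3.5.** *(a) For $\eta\in(0,1)$ and $M\in\mathbb N$ there are $r_0$ and numbers $e(\ell)$, $\ell\ge r_0$, such that every $Q(z,\ell)$ is $e(\ell)$-good with probability at least $1-\eta$, and*
$$\sum_{j=0}^Je(10^jr)\le C_\eta M^{-1}\sigma(C_\eta M10^Jr),\qquad r\ge r_0,\ J\ge0 .$$
*(b) There is $C_1\ge1$ such that, for large $\ell$, with probability at least $0.999$ the square $Q(z,\ell)$ has a net all of whose subpaths have $X\le C_1\sigma(C_1\ell)$.*

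*Proof.* Use Lemma 3.4 with $\eta':=\eta/8000$, $m:=4M\ell$ and $\varepsilon m=b/2$. Set $e(\ell):=d(m)/(\eta'M)$ and $g:=g_{Q(0,Am)}$. Take lattice translates $Q_{ij}$ of $Q(z,\ell)$ centered within $a_0$ of $3\ell(i,j)$, for $0\le i,j<M$.

Fix $j$ and one of the horizontal strips. A single $2m\times\varepsilon m$ rectangle runs through the copies of this strip in all $M$ squares $Q_{ij}$. A crossing of that rectangle contains disjoint crossings of all the copies. If its defect is at most $d(m)$, then at most $\eta'M$ of these have defect above $e(\ell)$.

For uniformly random $(i,j)$, each of the 4000 strips thus fails with probability at most $2\eta'$. All $Q_{ij}$ are good with the same probability, so (a) follows.

For (b), take $M=1$ and $\eta=1/2000$. Subpaths of the net then have $X\le e(\ell)+G(Q(0,Am))$, and Lemma 3.1 bounds the last term. ∎

### 3.3 Rerouting

A net in $Q(z,\ell)$ has two properties, valid for points of $Q(z,0.8\ell)$.

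- (N1) A path that starts at $x$ and leaves $Q(x,3b)$ meets the net before leaving. Indeed, the four strips neighboring the cell of $x$ enclose $x$.
- (N2) Let $x,x'$ be net vertices such that both coordinates of $x'-x$ are at least $10b$. Then at most three forward subpaths of the net lead from $x$ to $x'$, staying within $2b$ of the rectangle with corners $x,x'$.

To see (N2), suppose first that $x$ and $x'$ lie on crossings of different orientations. Then the part of the first crossing after $x$ meets the part of the second before $x'$. If the orientations agree, go through one perpendicular crossing halfway between them. The bound on retreats gives the confinement.

Write $\mathbf 1:=(1,1)$, and let $\rho(z)=0$. A path *passes through* $Q(z,\ell)$ if it is a concatenation $\pi_-\pi_0\pi_+$ such that:

- $\rho<0$ on $\pi_-$ and $\rho>0$ on $\pi_+$;
- $\pi_0\subset Q(z,\ell)$ runs from $Q(z-\frac\ell2\mathbf 1,\frac\ell{10})$ to $Q(z+\frac\ell2\mathbf 1,\frac\ell{10})$.

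The three *children* of $Q(z,\ell)$ are the disjoint squares $Q(z+i\frac\ell4(1,-1),\frac\ell{10})$, $i=-1,0,1$.

**Lemma 3.6.** *A path through an $e$-good square $Q(z,\ell)$ can be modified to pass through any prescribed child. The endpoints stay fixed, the new portions lie in $Q(z,0.7\ell)$, and the excess grows by at most $9e$.*

*Proof.* Let $x$ and $x'$ be the first and last net vertices of $\pi_0$. By (N1) they lie within $3b$ of its ends. Let $z'$ be the center of the child, and pick net vertices $y_\pm$ within $b$ of $z'\pm\frac\ell{20}\mathbf 1$.

Replace $\pi_0[x,x']$ by the routes $x\to y_-\to y_+\to x'$ given by (N2). These lie in $\{\rho<0\}$, in the child, and in $\{\rho>0\}$, respectively. The removed part has excess at least $g(x')-g(x)$. The inserted part has excess at most $g(x')-g(x)+9e$. ∎

**Proposition 3.7.** *There are $L_0$ and $C$, depending only on $p$, with the following property. Fix $\eta\le10^{-3}$ and $M$. Let $r\ge r_0(\eta,M)$, let $L\ge L_0$ be an integer, and put*
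$$R:=10^{2L},\qquad s:=Rr,\qquad\ell:=R^{20}r .$$
*Suppose that $h\ge C_1\sigma(C_1r)$ and that $\mathbb P(G(Q(x,r))>h)\le R^{-6}$ for all $x$. Then*
$$\Theta:=\sigma(s)-9h-9\sum_{j=0}^{40L}e(10^jr)\le C(\eta+R^{-19})\,\sigma(C_1\ell).$$

*Proof.* We may assume that $\sigma(s)>2h$.

*STEP 1 (A rare gain).* Consider a path attaining $G(Q(0,s))$. Its initial and final segments all have $X\le0$. Since $T\ge0$, the function $\rho$ along the path is smallest at its start and largest at its end.

By pigeonholing the endpoints, we find deterministic $x,x'\in Q(0,s)$ such that the following decreasing event $\mathcal B$ has probability at least $cR^{-4}$: some path in $Q(0,s)$ with this property of $\rho$, and with $X\le-\sigma(s)$, runs from $Q(x,r/50)$ to $Q(x',r/50)$.

Let $w$ be a vertex nearest to $x'-x+1.1r\mathbf 1$. Then $\|w\|\le3s$ and $\rho(w)>2r$.

*STEP 2 (Inserting a slab).* Given the weights $\tau$, define $\tau'$ as follows. Keep the weights of the edges in $\{\rho<0\}$, translate those in $\{\rho>0\}$ by $w$, and give all remaining edges fresh independent weights. Then $\tau'$ has the same law as $\tau$. For $z$ with $\rho(z)=0$, consider three events concerning $\tau'$.

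- $\mathcal B_z$ is the translate of $\mathcal B$ by a vertex nearest to $z+0.55r\mathbf 1-x$. It involves only fresh edges.
- $\mathcal N_z$ says that $Q(z,r)$ and $Q(z+w,r)$ have nets all of whose subpaths have $X\le h$.
- $\mathcal F_z$ says that one of these two squares has gain above $h$.

All three depend only on edges in $Q(z,5s)$. Call $Q(z,r)$ *fertile* if its $\tau$-gain is at most $h$, and
$$\mathbb P(\mathcal N_z\mid\tau)\ge\tfrac12,\qquad\mathbb P(\mathcal F_z\mid\tau)\le R^{-5}.$$
As $\rho(w)>2r$, fertility depends only on $\tau$ in $Q(z,r)$. It has probability at least $0.9$, by Proposition 3.5(b) and Markov's inequality. For a fertile square, Harris's inequality in the fresh weights gives
$$\mathbb P(\mathcal B_z\cap\mathcal N_z\setminus\mathcal F_z\mid\tau)\ge cR^{-4}.\tag{3.3}$$

Suppose that the event in (3.3) occurs, with $\gamma$ witnessing $\mathcal B_z$, and that $\pi$ passes through $Q(z,r)$. Build a path $\pi'$ as follows.

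1. Follow $\pi$ until $\pi_0$ first meets the first net.
2. Use (N2) to reach the first vertex of $\gamma$ on that net.
3. Follow $\gamma$ to its last vertex on the second net.
4. Use (N2) to reach the last vertex of $\pi_0+w$ on that net, and follow $\pi+w$ to its end.

Because $\sigma(s)>2h$, the path $\gamma$ is not a concatenation of a path in $Q(z,r)$ and a path in $Q(z+w,r)$. Hence its two junctions exist by (N1), and they occur in the right order.

Each of the three discarded pieces has excess at least $-h$. Each of the at most six net pieces has excess at most $h$. Therefore
$$X_{\tau'}(\pi')\le X_\tau(\pi)+9h-\sigma(s).\tag{3.4}$$

*STEP 3 (Branching).* Consider the descendants of $Q(0,\ell)$. Say that those of radius $10^jr$ have level $j$. For $j\ge1$, call such a square fertile if it is $e(10^jr)$-good and has at least two fertile children.

Let $q_j$ be the largest probability of not being fertile at level $j$. Children are disjoint, so $q_j\le\eta+3q_{j-1}^2$. By induction, $q_j\le2\eta+\frac16(0.6)^{2^j}$.

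If $Q(0,\ell)$ is fertile, chains of fertile squares lead to at least $2^{38L-2}\ge R^5$ squares of level $2L+2$. These are at distance at least $50s$ from each other. Continue each chain to one square of level 0. Given $\tau$, the corresponding events in (3.3) are independent.

Hence, with probability at least $1-q$, where $q:=2\eta+R^{-19}$, some fertile chain ends in a square for which that event occurs. By Lemma 3.6 and (3.4), every $\pi$ through $Q(0,\ell)$ then yields a path $\pi'$ with $X_{\tau'}(\pi')\le X_\tau(\pi)-\Theta$.

*STEP 4 (Iteration).* Let $I:=\lfloor1/(100q)\rfloor$. For $0\le i\le I$, put $\lambda_i:=\ell/50+3is\le\ell/20$. Let $Y_i$ be the least excess of a path in $Q(0,0.8\ell+\lambda_i)$ from $Q(-\frac\ell2\mathbf 1,\lambda_i)$ to $Q(\frac\ell2\mathbf 1,\lambda_i)$.

Such a path passes through $Q(0,\ell)$, and the resulting $\pi'$ is admissible for $Y_{i+1}$. So for every $u$,
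$$\mathbb P(Y_{i+1}\le u-\Theta)\ge\mathbb P(Y_i\le u)-q.$$
By Proposition 3.5(b) and (N2), $Y_0\le3C_1\sigma(C_1\ell)$ with probability at least $0.999$. On the other hand, $Y_I\ge-\sigma(\ell)$ with probability at least $1/2$. As $Iq\le0.01$, we conclude that $I\Theta\le4C_1\sigma(C_1\ell)$. ∎

### 3.4 Proof of Theorem 2.1

Put $\bar\sigma(\ell):=\sup_{t\ge1}t^{-3/4}\sigma(t\ell)$. By Lemma 3.1 this function is finite, nondecreasing and unbounded. It satisfies $\bar\sigma(t\ell)\le t^{3/4}\bar\sigma(\ell)$ for $t\ge1$.

Given $\zeta>0$, choose $\eta$ small and then $M$ large. With $L_0$ large enough, independently of $\zeta$, Propositions 3.5(a) and 3.7 give
$$\sigma(s)\le9h+\zeta\bar\sigma(R^{19}s)+\tfrac14\bar\sigma(s).\tag{3.5}$$
We use two choices of $h$.

*First choice.* The square $Q(0,\sqrt Rr)$ contains $cR$ disjoint lattice translates of $Q(x,r)$. Hence $\mathbb P(G(Q(x,r))>\sigma(\sqrt Rr))\le C/R$. By (3.2), $h=C\sigma(\sqrt Rr)$ is admissible.

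Replace $r$ by $tr$ in (3.5), multiply by $t^{-3/4}$, and take the supremum over $t\ge1$. For $f(k):=\bar\sigma(10^k)$ this gives
$$f(k)\le C_2f(k-L)+2\zeta f(k+38L),\qquad L\ge L_0,\quad k-2L\ge k_0(\zeta),$$
where $C_2\ge1$ does not depend on $\zeta$. Call a pair $(k,L)$ in this range *steep* if $f(k)\ge2C_2f(k-L)$. A steep pair satisfies $f(k+38L)\ge f(k)/(4\zeta)$.

Suppose that there is a steep pair, and take one with $L$ minimal.

- If $L=L_0$, then $f(k+38L)\le10^{38L_0}f(k)$.
- If $L>L_0$, no pair $(k',L-1)$ with $k'\ge k$ is steep, so $f(k+38L)\le(2C_2)^{76}f(k)$.

For small $\zeta$ both cases are impossible, so no pair is steep. Taking $L=\lfloor k/3\rfloor$ and iterating, we obtain $\bar\sigma(s^{20})\le C_3\bar\sigma(s)$ for large $s$, with $C_3$ independent of $\zeta$.

*Second choice.* There are arbitrarily large $s$ with $\sigma(s)\ge\bar\sigma(s)/2$: take $s=ts_0$, where $t$ nearly attains the supremum defining $\bar\sigma(s_0)$. Write such an $s$ as $Rr$ with $r\in[r_0,100r_0)$.

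Since always $G(Q(x,r))\le4r$, the choice $h=Cr_0$ is admissible. Then (3.5) gives
$$\tfrac14\bar\sigma(s)\le Cr_0+\zeta C_3\bar\sigma(s).$$
For $\zeta<1/(8C_3)$ this contradicts the unboundedness of $\bar\sigma$. ∎

## 4. Approximating sets by polygons

We return to the standard coordinates and put $L:=2n+1$. Let $D$ be the plane, the square $[-L/2,L/2]^2$ or the torus of side $L$ in the wired, free or periodic case, respectively. For $E\subset D$ with unit normal $\nu$, let $P(E):=\int_{\partial E}\beta(\nu)$. The walls of the square are not counted as boundary. By symmetry, a segment with displacement $x$ contributes $\beta(x)$.

### 4.1 The continuum problem

Define
$$\mathcal I(v):=\varphi\sqrt v\quad\text{(wired)},\qquad \mathcal I(v):=\kappa\min\{\varphi\sqrt v,\,2\beta_1L\}\quad\text{(free or periodic)}.$$
The two expressions in the minimum, multiplied by $\kappa$, are the perimeters of a droplet and of a band.

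We use Wulff's inequality $P(E)\ge\varphi\sqrt{|E|}$ in the plane, together with its stability [9]: if $P(E)\le(1+\epsilon)\varphi\sqrt{|E|}$, then $|E\triangle F|\le C\sqrt\epsilon\,|E|$ for some translate $F$ of $\sqrt{|E|}\,\widehat W$.

By symmetry, $W$ lies between a diamond of area $2\beta_1^2$ and a square of area $4\beta_1^2$. By Theorem 2.1 it is neither, so $1/4<v_*<1/2$. Theorem 2.1 and symmetry also give
$$\beta(x)>\beta_1|x_1|\qquad\text{if }x_2\ne0.\tag{4.1}$$
A droplet of area $v$ has width $2\sqrt{vv_*}$, so it fits in the box when $v\le(\frac12+o(1))L^2$.

**Lemma 4.1.** *Let $E=E_n$ be polygonal sets of area $v>0$, with $v\le(\frac12+o(1))L^2$ in the free and periodic cases. Then $P(E)\ge\mathcal I(v)$ for large $n$. If $P(E)\le(1+o(1))\mathcal I(v)$, there are droplets or bands $F$ of area $v$ with*
$$|E\triangle F|=o(v),\qquad P(F)=(1+o(1))\mathcal I(v).$$

*Proof.* The wired case is the result just quoted. In the other cases we distinguish two situations.

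Suppose first that some horizontal line and some vertical line both miss $\partial E$. Let $E'$ be whichever of $E$ and $D\setminus E$ avoids these lines. On the torus, $E'$ lifts to the plane. In the square, the lines split $E'$ into four parts $E_i'$, and we reflect each part in its two adjacent walls. Wulff's inequality then gives $P(E)\ge\frac\varphi2\sum_i\sqrt{|E_i'|}$. In both cases,
$$P(E)\ge\kappa\varphi\sqrt{|E'|}.$$

If $E'\ne E$, the right side exceeds $2\kappa\beta_1L$ by a fixed factor, because $v_*<1/2$. If $E'=E$, the inequality is proved, and near equality gives a droplet by stability. In the square, near equality forces one part $E_i'$ to carry almost all the area. Its reflected union is symmetric about the corner, so the approximating Wulff shape can be centered there.

Suppose next that every horizontal line meets $\partial E$; the vertical case is the same. Almost every such line then crosses $\partial E$ at least $2\kappa$ times. Hence
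$$P(E)\ge\beta_1\int|\nu_1|\ge2\kappa\beta_1L .$$
Near equality forces $v\ge(v_*-o(1))L^2$ and, by (4.1), $\int|\nu_2|=o(L)$. It also forces some horizontal line to cross exactly $2\kappa$ times. Every other horizontal section differs from this one by a set of length at most $\int|\nu_2|$. So $E$ is within area $o(L^2)$ of a band. ∎

### 4.2 Key propositions

Let $\mathbf C$ be $\mathbf C^\infty$ in the wired case and $\mathbf C^n$ otherwise. In this subsection $\epsilon$ is small, $m\ge1/\epsilon$, and the configuration is fixed. We work in the box, in the torus, or well inside a square of the plane. We assume that all points there are $(m,\epsilon)$-regular, and that $\mathbf C$ is related to $\mathbf K_m$ as at the end of Section 2.

**Proposition 4.2 (Shapes to sets).** *Let $F$ be a droplet, or a band of width at least $cL$, of area $v\ge Cm^2$. There is $B\subset\mathbf C$ that agrees with $F\cap\mathbf C$ outside the $Cm$-neighborhood of $\partial F$ and satisfies*
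$$|\partial B|\le(1+C\epsilon)P(F),\qquad\big||B|-\theta v\big|\le\epsilon v+Cm\sqrt v .$$

*Proof.* Mark points along $\partial F$ at spacings between $m/2$ and $m$, including any ends on the walls. Round them to dual vertices and join consecutive ones by (R2). In the free case, close the resulting path along the walls, which cuts no edge of the box.

Let $B$ consist of the vertices of $\mathbf C$ on the $F$-side of these closed paths, sides being determined by crossing parity. Every edge of $\partial B$ is crossed by one of the paths from (R2), which gives the first bound. The second follows from (R3). ∎

**Proposition 4.3 (Sets to polygons).** *Let $A\subset\mathbf C$ be finite and connected, with diameter above $2m$. There are a polygonal set $E$ and at most $C|\partial A|/m$ chords $[x_i,y_i]$ of length at most $m$, covering $\partial E$, such that*
$$P(E)\le\sum_i\beta(y_i-x_i)\le(1+C\epsilon)|\partial A|.\tag{4.2}$$
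*Each chord shorter than $m$ follows its own chord of length $m$. The unit squares centered at the points of $A$ lie in $E\cup\mathcal N$, where $\mathcal N:=\bigcup_iQ(x_i,m)$. Moreover,*
$$|A|\le(\theta+\epsilon)|E|+Cm|\partial A|,\tag{4.3}$$
$$(\theta-\epsilon)|E|\le|A|+Cm^2|\partial A|+CmL.\tag{4.4}$$

*Proof.* The boundary in $D$ of the union of these unit squares splits into edge-disjoint dual trails. Each trail is closed or has both ends on the walls. Their weights sum to $|\partial A|$.

Call a trail *short* if it stays within distance $m$ of its starting point. A short trail bounds, modulo 2, a region of diameter at most $2m$. This region misses $A$: otherwise it would contain all of $A$, since paths in $A$ cross no trail. Taking the symmetric difference with all these regions gives a set $\tilde A\supset A$ bounded by the long trails.

Cut each long trail whenever the displacement of the current piece reaches norm $m$. Replace every piece by its chord, changing $\tilde A$ modulo 2 accordingly. The result is $E$, and it agrees with $\tilde A$ outside $\mathcal N$. At least half of the pieces have displacement of norm $m$. So (R1) gives both the bound on the number of chords and (4.2).

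Tile $D$ by rectangles with sides in $[m,2m]$. The tiles meeting $\mathcal N$ have total area at most $Cm|\partial A|$, and every other tile lies inside or outside $E$. Thus (R3) gives (4.3).

A short trail that encloses a vertex of $\mathbf C$ has weight at least 1. Hence $|\tilde A\cap\mathbf C|\le|A|+Cm^2|\partial A|$, and (R3) gives (4.4). ∎

In the plane, combine (4.2), (4.3) and Wulff's inequality. Components of diameter at most $2m$ have at most $Cm^2$ vertices. So any finite $A\subset\mathbf C^\infty$ with components $A_i$ satisfies
$$|A|\le(1+C\epsilon)\,\theta\varphi^{-2}\sum_i|\partial A_i|^2+Cm^2|\partial A|.\tag{4.5}$$

## 5. Proof of main theorems

Unless stated otherwise, $m=m_n$ and $\epsilon=\epsilon_n$. Call a connected set $U\subset\mathbf C^n$ *efficient* if $|U|\ge\frac12a\log^2n\,|\partial U|$.

### 5.1 Dangling ends

**Lemma 5.1.** *Let $\lambda>1$. With probability tending to one, every efficient set of diameter at most $2m$ has fewer than $\lambda a\log^2n$ vertices. For $\lambda=3$ this holds almost surely for large $n$.*

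*Proof.* Put $N:=\lambda a\log^2n$. An efficient set of diameter at most $2m$ has at most $C\sqrt{\log n}$ boundary edges. Closing them turns it into a cluster. This changes probabilities by a factor of at most $(Cm^2)^{C\sqrt{\log n}}=n^{o(1)}$.

It therefore suffices to bound the probability that a given vertex lies in a cluster with at least $N$ vertices and diameter at most $2m$. If the cluster touches no free wall, (1.1) gives the bound $n^{-2\sqrt\lambda+o(1)}$.

Suppose that it touches two free walls. On each wall, fix the contact point farthest from the corner; there are $O(m^2)$ choices. Let $q$ be the probability that a quadrant has a finite cluster with at least $N$ vertices and these farthest contacts.

Partition $\mathbb Z^2$ into four quadrants, and impose the reflected event in each. Fill each of the four clusters by adding the finite components of its complement in its quadrant. Each filled cluster meets each wall exactly in the segment from the corner to the fixed contact. Hence all edges leaving the union of the four filled clusters are closed.

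Opening the four edges between mirror-image contacts creates a finite cluster with at least $4N$ vertices. So $p^4q^4\le\mathbb P(4N\le|\mathbf C(0)|<\infty)$, and $q\le n^{-\sqrt\lambda+o(1)}$.

If the cluster touches one wall, fix its two extreme contacts and reflect once. This gives $q\le n^{-\sqrt{2\lambda}+o(1)}$. Summing over vertices, the total probability is at most
$$n^{o(1)}\big(n^{2-2\sqrt\lambda}+n^{1-\sqrt{2\lambda}}+n^{-\sqrt\lambda}\big).$$
This tends to zero for $\lambda>1$ and is summable for $\lambda=3$. ∎

**Lemma 5.2.** *Let $\delta\in(0,1)$. Almost surely, for large $n$ and every integer $1\le r\le a\log^2n$, some $U\subset\mathbf C^n$ has $|\partial U|=1$ and $(1-\delta)r\le|U|\le r$.*

*Proof.* Uniformly in these $r$,
$$\mathbb P\big((1-\delta)r\le|\mathbf C(0)|\le r\big)\ge n^{-2+\delta/2}.$$
For large $r$ this follows by subtracting two instances of (1.1), and for bounded $r$ it is trivial.

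Let $x$ be a rightmost vertex of $\mathbf C(0)$. Given the cluster, the half-plane to the right of $x$ is unexplored. Half-planes percolate for $p>1/2$ [12], so with probability at least $c$ the right neighbor of $x$ is connected to distance $m$ within that half-plane. Open the edge from $x$ to this neighbor.

Thus a square of side $\log^3n$ contains a suitable set, attached to $\mathbf K_m$, with probability at least $n^{-2+\delta/3}$. There are $cn^2/\log^6n$ disjoint such squares in $\mathrm B(n/2)$. Independence and Borel–Cantelli finish the proof. ∎

### 5.2 Proofs of limit values and shapes

*Proof of Theorem 1.1.* For $r\ge r_n$ we have $\phi_n(r)=(1+o(1))\mathcal I(r/\theta)/r$. The upper bound in this range follows from Proposition 4.2, applied to the better of a droplet and a band of area slightly below $r/\theta$. For $r\le r_n$ it follows from Lemma 5.2.

For the lower bound we may take a connected minimizer $U$, because every component of a minimizer is a minimizer. Its ratio is at least $1/r$. If $U$ is not efficient, or has diameter at most $2m$, then Lemma 5.1 shows that its ratio is also at least $1/(\lambda a\log^2n)$.

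Otherwise $m|\partial U|=o(|U|)$, and we claim that
$$|\partial U|\ge(1-o(1))\,\mathcal I(|U|/\theta).\tag{5.1}$$
This is trivial unless $|\partial U|\le Cn$. In that case (4.3) and (4.4) give
$$(1-o(1))|U|/\theta\le|E|\le(\tfrac12+o(1))L^2,$$
and (5.1) follows from (4.2) and Lemma 4.1.

Since $\mathcal I(v)/v$ decreases, the ratio of such a set is at least $(1-o(1))\mathcal I(r/\theta)/r$. Taking $\lambda$ close to 1 proves the first assertion. For $r\ge10r_n$ we have $\phi_n(r)\le1/(\sqrt{10}\,a\log^2n)$, so $\lambda=3$ proves the second. ∎

*Proof of Theorem 1.2.* In part 1, a connected minimizer has ratio $(1+o(1))/(a\log^2n)$, so it is efficient. As $r\le(1-\delta)r_n$, (5.1) rules out a diameter above $2m$. Lemma 5.1, with $\lambda$ close to 1, then gives both conclusions.

For part 2, consider any sequence of volumes $r$ and minimizers $U$, on the events used in the preceding proof. We may pass to subsequences. Put $v:=r/\theta$.

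*STEP 1 (Volume).* By Theorem 1.1 and Lemma 5.1, every component of $U$ is efficient and has diameter above $2m$. Since $\mathcal I(v)/\sqrt v$ is nonincreasing, (5.1) forces each component to have $(1-o(1))r$ vertices. So $U$ is connected, $|U|\sim r$ and $|\partial U|\sim\mathcal I(v)$.

*STEP 2 (Closeness in area).* Take $E$ and $\mathcal N$ from Proposition 4.3. By (4.3), $|E|\ge(1-o(1))v$. The matching upper bound follows from (4.4) if $v\ge cL^2$. If $v=o(L^2)$, it follows from $\mathcal I(|E|)\le P(E)\le(1+o(1))\mathcal I(v)$.

Lemma 4.1 now provides a droplet or band $F$ of area $v$ with $|E\triangle F|=o(v)$ and $P(F)\sim\mathcal I(v)$. The last relation determines the type of $F$ when $|r/r_n'-1|\ge\delta$.

*STEP 3 (Hausdorff distance).* Fix a small $\eta>0$ and put $s:=\eta\sqrt v$. Rescale by $v^{-1/2}$, and use lower semicontinuity of $P$ on open sets. The chords within distance $s$ of $\partial F$ then contribute $(1-o(1))P(F)$ to the sum in (4.2). Consequently, the squares of $\mathcal N$ farther than $2s$ from $\partial F$ have total diameter $o(\sqrt v)$.

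Let $x\in D$ be at distance more than $5s$ from $F$. Consider the connected curves $D\cap\partial Q(x,t)$, $s\le t\le2s$. All but a vanishing fraction of them miss $\mathcal N$, and hence lie inside or outside $E$. As $|E\setminus F|=o(v)$, one of them misses $E\cup\mathcal N$. If $x\in U$, connectedness gives $U\subset Q(x,2s)$, which contradicts $|U|\sim\theta v$ for small $\eta$.

Conversely, suppose that $x\in F$ and that $Q(x,s)$ misses $U$. The tiling used for (4.3) then gives $|U|\le\theta(1-c\eta^2+o(1))v$, again a contradiction. So the Hausdorff distance between $U$ and $F$ is eventually at most $5\eta\sqrt v$. ∎

Corollary 1.3 follows, since $|\mathbf C^n|/2\sim2\theta n^2$ and $r_n'=4v_*\theta n^2$ with $v_*<1/2$.

**Lemma 5.3.** *The norm $\beta$ equals the boundary norm $\beta_p$ of [5].*

*Proof.* By [5, Corollary 2.4], the edges dual to the right boundary of a right-most path form a dual path. Its weight is the right-boundary length, and its ends are within bounded distance of those of the original path. Hence $\beta\le\beta_p$, and $W$ is contained in the Wulff shape $W_p$ of $\beta_p$.

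Comparing the wired case of Theorem 1.1 with [5, Theorems 1.4 and 1.6] gives $|W|=|W_p|$. So the two convex bodies coincide. ∎

### 5.3 Proof of Theorem 1.4

Let $U$ be a minimizer, and put $\ell:=\sqrt{|U|/\theta}$. By [5, Theorems 1.2, 1.4, 1.7 and 1.8], we have $\ell\ge c\sqrt n$ and $|\partial U|\sim\varphi\ell$, and $U$ is within Hausdorff distance $o(\ell)$ of a translate $F$ of $\ell\widehat W$. By (R3), $U$ then misses only $o(\ell^2)$ vertices of $\mathbf C^\infty\cap F$.

Let $H$ be a hole, and put $b:=|\partial H|$ and $U':=U\cup H$. Then $|\partial U'|=|\partial U|-b$. Applying (4.5) to $U'$ gives $b=o(\ell)$.

Fix $\zeta>0$ and suppose that $b\ge\zeta\log n$. By (2.5), $|H|\le C_\zeta b^2$. For a large integer $K$, put
$$t:=Kb,\qquad\delta:=2C_\zeta/K^2 .$$
We will remove about $\delta t^2$ vertices from $U'$ at a cost of at most $b/2$.

*STEP 1 (Choosing a place).* Call $z\in\mathbb Z^2$ *good* if all points of $Q(z,3t)$ are $(\lfloor t^{1/3}\rfloor,\delta)$-regular. By (R3), (R4) and (2.5), for large $K$ the set $\mathbf K_{\lfloor t^{1/3}\rfloor}$ equals $\mathbf C^\infty$ on $Q(z,2t)$. So Section 4.2 applies there.

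Call a $t\times t$ block good if all its points are good. Almost surely, for large $n$ and all integers $t\ge\log n$, the following holds. Every rectangle in $\mathrm B(2n)$ with sides at least $\max\{n^{1/3},10t\}$ and height $h$ has $ch/t$ disjoint left-to-right crossings by good blocks.

For $t\ge\log^4n$ this holds because all blocks are good, by (2.4). For smaller $t$, the blocks are finitely dependent and are bad with probability $o(1)$. A Peierls bound shows that at least half of the blocks on every self-avoiding top-to-bottom $*$-path are good, and Menger's theorem applies.

Take a horizontal rectangle of height $c\ell$ that runs from well inside $F$ to well outside $F$, and stays at distance $c\ell$ from the origin. Its good crossings contain $c\ell^2$ points deep inside $F$. Let
$$\psi(z):=|U'\cap(z+t\widehat W)|.$$
If such a point has $\psi(z)<\delta t^2$, then $z+t\widehat W$ contains at least $\theta t^2/2$ vertices of $(\mathbf C^\infty\cap F)\setminus U$. By double counting, only $o(\ell^2)$ points are of this kind.

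So some crossing contains a point with $\psi\ge\delta t^2$. The function $\psi$ vanishes at the outer end of the crossing and changes by at most $Ct$ per step. Hence there is a good $z$ in the rectangle with $\psi(z)=\delta t^2+O(t)$.

*STEP 2 (Cutting).* Apply Proposition 4.2 to $z+t\widehat W$, obtaining a set $B$. Then
$$|\partial B|\le(1+C\delta)\varphi t,\qquad|B\cap U'|=(2+o(1))C_\zeta b^2,\qquad|B\setminus U'|\ge(\theta-C\delta)t^2.$$
By (4.5) at scale $\lfloor t^{1/3}\rfloor$, we have $|\partial(B\setminus U')|\ge(1-C\delta)\varphi t$. Checking edge by edge shows that
$$|\partial(U'\setminus B)|+|\partial(B\setminus U')|\le|\partial U'|+|\partial B|.$$
Since $\delta t=2C_\zeta b/K$, for large $K$ the set $U'':=U'\setminus B$ satisfies
$$|\partial U''|\le|\partial U|-b/2,\qquad|U|-3C_\zeta b^2\le|U''|\le|U|.$$
As $b=o(\ell)$, its ratio is strictly smaller than that of $U$. In the wired problem this is a contradiction.

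*STEP 3 (The anchor).* In the anchored problem, let $U_0$ be the component of the origin in $U''$. It is adjacent to $B$, so it has diameter at least $c\ell$. By (2.5), $|\partial U_0|\ge c\ell$.

Applied to $U''$, (4.5) shows that one component carries all of $\partial U''$ except for $b'=o(\ell)$ edges. This component must be $U_0$. By (4.5) again, the other components contain at most $Cb'(b'+m^2)=o(b'\ell)$ vertices. Discarding them does not increase the ratio, so $U_0$ beats $U$, a contradiction.

Thus $|\partial H|=o(\log n)$, and (2.5) gives $\operatorname{diam}H\le C\log n$.

*STEP 4 (Holes are rare).* Let $\Psi(n)$ be the anchored minimum. If a minimizer for $n$ has a hole, then filling the hole shows that
$$\Psi(n+C\log^2n)\le(1-c/\sqrt n)\,\Psi(n).$$
The function $\Psi$ is nonincreasing, and $\Psi(3N)\ge c\Psi(N)$ by [5]. Therefore $[N,2N]$ contains at most $C\sqrt N$ such values of $n$ that are pairwise $C\log^2N$ apart. It thus contains at most $C\sqrt N\log^2N$ of them in all. Summing over dyadic intervals completes the proof. ∎
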